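\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{rhp}[theorem]{Riemann--Hilbert Problem}
\numberwithin{equation}{section}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ai}{Ai}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\T}{\mathbb T}
\newcommand{\x}{\mathsf x}
\newcommand{\y}{\mathsf y}
\newcommand{\Q}{\mathcal Q}
\newcommand{\Gi}{\Gamma^{\rm in}}
\newcommand{\Go}{\Gamma^{\rm out}}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}

\title{The merging of two Gaussian free fields in hexagon tilings\\ and Painlev\'e II}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
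We study lozenge tilings of large hexagons in which every column has its own weight. If the weights form two separated groups, the liquid region can have two components, which touch at a critical value of the parameters. Our main result describes how the two fluctuation fields merge at this transition. Their covariance is a product of two Poisson kernels with pole at the tacnode, multiplied by the square of the Hastings--McLeod solution of Painlev\'e II. The formula holds with relative error $o(1)$ throughout the transition: where the covariance is exponentially small, in the critical window, and where the components have already joined. The weights need not be periodic or regular. We also find the local process at the tacnode. Changing the sides of the hexagon by $k$ lattice units changes both the Painlev\'e function and the local process, and we determine them for every $k$. For two-periodic weights this answers two questions of Charlier, Duits, Kuijlaars and Lenells.
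\end{abstract}

\tableofcontents

\section{Introduction}

We consider lozenge tilings of the hexagon with corners $(0,0)$, $(0,N)$, $(M,M+N)$, $(L,M+N)$, $(L,M)$ and $(L-M,0)$. A lozenge of type I is spanned by $(0,1)$ and $(1,1)$, one of type II by $(0,1)$ and $(1,0)$, and one of type III by $(1,0)$ and $(1,1)$. Given positive numbers $\alpha_0,\dots,\alpha_{L-1}$, we assign the weight $\alpha_l$ to each lozenge of type II in column $l$. A tiling is chosen with probability proportional to the product of its weights.

Charlier, Duits, Kuijlaars and Lenells \cite{CDKL} analyzed the regular hexagon with weights $\alpha,1,\alpha,1,\dots$. They proved that the liquid region consists of two ellipses for $\alpha<\frac19$ and is connected for $\alpha>\frac19$. At $\alpha=\frac19$ the ellipses touch in a tacnode. They left two questions about this transition \cite[Remarks 2.13 and 2.14]{CDKL}. Is the local limit the tacnode process? And how do the two independent Gaussian free fields, which one expects on the two ellipses, become a single field?

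The Gaussian free field was predicted for general domains by Kenyon and Okounkov \cite{KO}. It has been established in many models, see \cite{Ahn,BF,BuG,Pet} and the recent works \cite{BGG,Hu}. Such limit theorems do not detect an interaction between two liquid regions that tends to zero, and we know of no earlier description of two fields in the course of merging. The tacnode process was found in \cite{AFvM,DKZ,J}, in its asymmetric form in \cite{DKZ,FV}, and for domino tilings in \cite{AJvM}. Buckingham and Liechty \cite{BL} obtained a deformation with an integer parameter for Brownian bridges on a circle. Tacnodes are excluded in the edge universality theorem of \cite{AH}. For recent progress on periodic hexagons we refer to \cite{HK}.

We answer both questions, for arbitrary column weights with a gap. Informally, the heights at two points on different sides of the tacnode satisfy
\begin{equation}\label{eq:informal}
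\Cov\big(h(\x),h(\x')\big)\approx \frac{q(s)^2}{\ell^{2}}\,\mathcal P(z^-(\x))\,\mathcal P(z^+(\x')).
\end{equation}
Here $\ell$ is of order $L^{1/3}$, $s$ measures the distance to criticality, and $q$ is the Hastings--McLeod function. The maps $z^\pm$ uniformize the two liquid regions, and $\mathcal P$ is the Poisson kernel with pole at the tacnode. So to leading order the fields interact through a single mode. The function $q^2$ is familiar as the specific heat of critical unitary matrix models and Toeplitz determinants \cite{BDJ,PS}.

For the precise statements we use paths. The lozenges of types I and II form $N$ non-intersecting paths, from $(0,j+\frac12)$ to $(L,M+j+\frac12)$ for $0\le j<N$. Suppose no weight equals $1$. We call column $l$ \emph{small} if $\alpha_l<1$ and \emph{large} otherwise, and put
\[
\rho_l=\min(\alpha_l,\alpha_l^{-1}),\qquad k=M-\#\{\text{small columns}\}.
\]
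We shear the picture by subtracting from the ordinate at abscissa $m$ the number of small columns $l<m$. A \emph{site} $\x=(m,x)\in\mathbb Z^2$ is occupied if a path passes through $(m,x+\frac12)$ in the sheared picture. Otherwise it is a \emph{hole}, which inside the hexagon is a lozenge of type III. The paths now run from $0,\dots,N-1$ to $k,\dots,k+N-1$. Replace $z$ by $-z$ and normalize, which does not affect the measure. Then the transition symbols become
\[
t_l(z)=\frac{1-\rho_l/z}{1-\rho_l}\quad(l\text{ small}),\qquad t_l(z)=\frac{1-\rho_lz}{1-\rho_l}\quad(l\text{ large}).
\]
Write $t_{m,m'}=\prod_{m\le l<m'}t_l$ and $W(z)=z^{-N-k}t_{0,L}(z)$. Let $\T$ be the unit circle, and put $\mathbf a\wedge\mathbf b=\det(\mathbf a,\mathbf b)$ for $\mathbf a,\mathbf b\in\mathbb C^2$. Our starting point is the formula of Duits and Kuijlaars \cite[Theorem 4.7]{DK}, written as in \cite[Proposition 5.3]{CDKL}.

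\begin{proposition}\label{prop:DK}
There is a unique matrix $Y$, analytic off $\T$, with $Y_+=Y_-\left(\begin{smallmatrix}1&W\\0&1\end{smallmatrix}\right)$ on $\T$ and $Y=(I+O(z^{-1}))z^{N\sigma_3}$ at infinity. Its first column $\mathbf p$ is polynomial. The occupied sites form a determinantal process with kernel
\begin{multline*}
K(\x,\x')=-\frac{\chi_{m>m'}}{2\pi i}\oint_\T\frac{t_{m',m}(z)\,dz}{z^{x-x'+1}}\\
+\frac1{(2\pi i)^2}\oint_\T\oint_\T\frac{\mathbf p(w)\wedge\mathbf p(z)}{z-w}\,W(w)\frac{t_{0,m}(z)\,w^{x'}}{t_{0,m'}(w)\,z^{x+1}}\,dz\,dw .
\end{multline*}
\end{proposition}

The holes are then determinantal with kernel $\widehat K=\delta_{\x,\x'}-K$.

\section{Statement of results}

\subsection{Preliminaries}

Let $L\to\infty$. The weights, $M$ and $N$ may depend on $L$. Put
\[
\mu_l=\frac{\rho_l}{1-\rho_l},\qquad \nu_l=\frac{\rho_l}{(1-\rho_l)^2},\qquad \kappa_l=\frac{\rho_l(1+\rho_l)}{(1-\rho_l)^3}.
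\]
We fix $\delta>0$ and assume only that
\begin{equation}\label{eq:assume}
\delta\le\rho_l\le1-\delta\ \text{ for all }l,\qquad \sum_{l\text{ small}}\nu_l=\sum_{l\text{ large}}\nu_l .
\end{equation}
The first condition says that the weights have a gap. The second is a normalization, since multiplying all weights by one constant does not change the measure. Non-constant periodic weights can always be normalized to satisfy \eqref{eq:assume}. Define
\[
N_c=\sum_l\mu_l,\qquad \ell=\Big(\frac12\sum_l\kappa_l\Big)^{1/3},\qquad s=\frac{N+k-N_c}{\ell}.
\]
The transition takes place at $N=N_c$, and positive $s$ is the low temperature side. We work in one of two regimes:
\begin{itemize}
\item[(A)] $k=0$ and $N-N_c=o(L)$;
\item[(B)] $k\in\mathbb Z$ is fixed and $s$ is bounded.
\end{itemize}

\subsection{The functions $\Q_k$}

Let $\theta_0(Z)=Z^3/3-sZ$. Let $\Sigma$ consist of the rays $\arg Z=\pm\pi/4$. The contours $\Sigma$ and $-\Sigma$, both oriented upwards, bound a right sector, a left sector and a middle region.

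\begin{rhp}\label{rhp:Psi}
Find a $2\times2$ matrix $\Psi=(\Psi_1,\Psi_2)$, analytic off $\pm\Sigma$ and locally bounded, such that
\[
\Psi_{\rm right}=\Psi_{\rm mid}\mat1{e^{\theta_0}}01\ \text{on }\Sigma,\qquad \Psi_{\rm left}=\Psi_{\rm mid}\mat10{e^{-\theta_0}}1\ \text{on }-\Sigma,
\]
and, with coefficients depending on $s$,
\[
\Psi(Z)=\Big(I+\frac1Z\mat bu{-v}{-b}+O(Z^{-2})\Big)Z^{k\sigma_3}\qquad\text{as }Z\to\infty .
\]
\end{rhp}

Let $q$ be the solution of $q''=sq+2q^3$ with $q\sim\Ai(s)$ as $s\to+\infty$. It is positive, and $q^2\sim-s/2$ as $s\to-\infty$.

\begin{proposition}\label{prop:PII}
Problem \ref{rhp:Psi} has a unique solution for all $k\in\mathbb Z$ and $s\in\mathbb R$. The function $\Q_k=uv$ is positive, $\Q_{-k}=\Q_k$, and $\Q_0=q^2$. For $k\ge1$, starting from $q_0=q$,
\[
\Q_k(s)=\frac{k}{q_{k-1}(s)^2}\int_s^\infty q_{k-1}(r)^2\,dr,\qquad q_k=\Q_k\,q_{k-1},
\]
and $\Q_k(s)\sim k/(2\sqrt s)$ as $s\to+\infty$.
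\end{proposition}

\subsection{Saddle points and the liquid regions}

Let $X_l(z)=\rho_l/(z-\rho_l)$ for small $l$ and $X_l(z)=\rho_lz/(1-\rho_lz)$ for large $l$. Let $I_m$ consist of the small columns $l<m$ and the large columns $l\ge m$. Put
\[
x^-_m(z)=\sum_{l\in I_m}X_l(z),\qquad x^+_m(z)=N+k-\sum_{l\notin I_m}X_l(z).
\]
For real $x$, the equation $x_m^\pm(z)=x$ has at most one solution $z^\pm(m,x)$ in the upper half plane, see Lemma \ref{lem:slice}. The points $(m,x)$ at which $z^-$ exists form the lower liquid region, and those at which $z^+$ exists form the upper one. Define
\[
y_m=\lfloor x_m^-(1)\rfloor,\qquad V_m=\frac{dx_m^-}{dz}(1)=\frac12\sum_l\nu_l-\sum_{l<m}\nu_l .
\]
At criticality the line $x=y_m$ separates the two regions. They touch where $V_m$ changes sign, and in both coordinates $z^\pm$ the tacnode is the boundary point $1$. We say that $m$ is \emph{on the left} if $V_m\ge\delta L$ and \emph{on the right} if $V_m\le-\delta L$. Since $\delta$ is arbitrary, this only excludes a small neighborhood of the column of the tacnode.

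The function $\theta(z)=\int_1^z(x_m^-(w)-x_m^+(w))\frac{dw}w$ does not depend on $m$. If $s\le0$, put $\hat s=s$. If $s>0$, then $\theta$ has a local maximum and a local minimum on the real line near $1$, and we define $\hat s>0$ by letting $\frac43\hat s^{3/2}$ be their difference. We will see that $\hat s=s(1+O(s/\ell^2))$.

\subsection{Main result}

The height $h(m,x)$ is the number of occupied sites $(m,x')$ with $x'<x$. Put $\bar h=h-\mathbb Eh$. For continuous $\varphi:\mathbb R\to\mathbb R$ we test the lower and the upper field by
\[
H^-_m(\varphi)=\frac1L\sum_{x\le y_m}\varphi(\tfrac xL)\,\bar h(m,x),\qquad H^+_m(\varphi)=\frac1L\sum_{x>y_m}\varphi(\tfrac xL)\,\bar h(m,x).
\]
We also set
\[
\mathcal P(z)=\frac1\pi\frac{\Im z}{|z-1|^2},\qquad \mathcal P_m^\pm(\varphi)=\frac1L\int\varphi(\tfrac xL)\,\mathcal P(z^\pm(m,x))\,dx,
\]
where the integral is over those $x$ for which $z^\pm(m,x)$ exists. These quantities are $O(1)$.

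\begin{theorem}\label{thm:main}
Assume \eqref{eq:assume} and either {\rm(A)} or {\rm(B)}. Let each of $m,m'$ be on the left or on the right, and let $\varphi,\psi$ be continuous. Then
\[
\Cov\big(H^-_m(\varphi),H^+_{m'}(\psi)\big)=\frac{\Q_k(\hat s)}{\ell^2}\Big(\mathcal P^-_m(\varphi)\,\mathcal P^+_{m'}(\psi)+o(1)\Big)\qquad\text{as }L\to\infty.
\]
\end{theorem}

The next theorem identifies the two fields, up to and including the critical window. Let $\mathcal G(z,z')=\frac1{2\pi^2}\log\big|\frac{z-\bar z'}{z-z'}\big|$.

\begin{theorem}\label{thm:GFF}
Assume \eqref{eq:assume} and {\rm(A)}, with $s$ bounded from below. Take finitely many variables $H^\pm_m(\varphi)$, with $\varphi$ polynomial and each $m$ on the left or on the right. Their joint law is at L\'evy--Prokhorov distance $o(1)$ from a centered Gaussian law. In this law variables of opposite signs are independent, and those of equal sign have covariance
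\[
\frac1{L^2}\iint\varphi(\tfrac xL)\,\psi(\tfrac{x'}L)\,\mathcal G\big(z^\pm(m,x),z^\pm(m',x')\big)\,dx\,dx' .
\]
\end{theorem}

\subsection{Local process at the tacnode}

\begin{theorem}\label{thm:local}
Assume \eqref{eq:assume} and {\rm(B)}, with $s$ convergent, and use the same letter for its limit. Let $\x=(m,x)$ satisfy
\[
V_m/\ell^2\to-2\tau,\qquad (x-y_m)/\ell\to\xi,\qquad \sum_{l\in I_m}\kappa_l\Big/\sum_l\kappa_l\to\beta\in(0,1).
\]
Let $\x'$ correspond to $(\tau',\xi')$ in the same way, with $m'=m$ if $\tau'=\tau$. Put
\[
\mathcal F^-_{\tau,\xi}(Z)=e^{\beta Z^3/3-\tau Z^2-\xi Z},\qquad \mathcal F^+_{\tau,\xi}=e^{-\theta_0}\mathcal F^-_{\tau,\xi}.
\]
Then $\ell\widehat K(\x,\x')$ converges, uniformly for $\xi,\xi'$ in compact sets, to
\begin{multline}\label{eq:limit}
-\chi_{\tau<\tau'}\frac{e^{-(\xi-\xi')^2/4(\tau'-\tau)}}{\sqrt{4\pi(\tau'-\tau)}}\\
+\frac1{(2\pi i)^2}\iint\frac{\big(\mathcal F^-_{\tau,\xi}\Psi_1+\mathcal F^+_{\tau,\xi}\Psi_2\big)(Z)\wedge\big(\Psi_2/\mathcal F^-_{\tau',\xi'}+\Psi_1/\mathcal F^+_{\tau',\xi'}\big)(Z')}{Z-Z'}\,dZ\,dZ'.
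\end{multline}
In each variable, terms with $\Psi_1$ are integrated over $\Sigma+1$ and terms with $\Psi_2$ over $-\Sigma-1$. For $k=0$ this is, after a linear change of coordinates, the extended tacnode kernel of \cite{FV,J}. It is the symmetric one if $\beta=\frac12$.
\end{theorem}

Periodic weights give $\beta=\frac12$. In the symmetric case with $k=0$, a formula of the type \eqref{eq:limit} is due to Liechty and Wang \cite{LW}. The Painlev\'e II problems with $k\ne0$ also govern the $k$-tacnode process of \cite{BL}. In our model $|k|$ is the number of lines of holes that pass from one family to the other.

\subsection{The two-periodic hexagon}

In the model of \cite{CDKL} we have $L=2N$, $k=0$ and $\rho_l=\sqrt\alpha$. Thus $N_c=2N\sqrt\alpha/(1-\sqrt\alpha)$, which equals $N$ exactly at $\alpha=\frac19$, and there $\ell^3=3N/2$. Regime (A) covers every sequence $\alpha\to\frac19$. The factor in Theorem \ref{thm:main} satisfies
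\[
\frac{q(\hat s)^2}{\ell^2}\sim
\begin{cases}
\dfrac{e^{-\frac43\hat s^{3/2}}}{4\pi\ell^2\sqrt{\hat s}},& N^{2/3}(\alpha-\frac19)\to-\infty,\\[10pt]
(\frac32N)^{-2/3}\,q\big(-\frac92(\frac32)^{2/3}\gamma\big)^2,& N^{2/3}(\alpha-\frac19)\to\gamma,\\[6pt]
\frac94(\alpha-\frac19),& N^{2/3}(\alpha-\frac19)\to+\infty .
\end{cases}
\]
In the middle case, the lozenges of type III near the center converge to the symmetric tacnode process, by Theorem \ref{thm:local}.

\subsection{Some comments on the results}

\begin{remark}[The connected phase]
Glue two upper half planes crosswise along a slit from $1$ to $1+i\varepsilon$. As $\varepsilon\to0$, the Green's function between the two sheets is asymptotic to $\frac{\varepsilon^2}4\mathcal P(z)\mathcal P(z')$. In the high temperature Riemann surface of \cite{CDKL}, the slit has $\varepsilon^2\sim9(\alpha-\frac19)$. So the third line above agrees with a single Gaussian free field on the connected region.
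\end{remark}

\begin{remark}[Double dimers]\label{rem:loops}
Superimpose two independent tilings. Given the resulting loops, the height difference jumps across them by independent fair signs. Hence $2\Cov(h(\x),h(\x'))$ is the expected number of loops surrounding both points, and in particular it is non-negative. Theorem \ref{thm:main} therefore counts loops that pass through the neck.
\end{remark}

\begin{remark}[Limitations]
For $k\ne0$ we treat only bounded $s$, and we do not prove the analogue of Theorem \ref{thm:GFF}. Weights that vary within a column are not covered.
\end{remark}

\subsection{Overview of the rest of the paper}

Section \ref{sec:PII} treats the model problem. In Section \ref{sec:phase} we show that the level curves of $|ze^{1-z}|$ are descent contours for each column separately. This is why the weights need no regularity. Section \ref{sec:RH} contains the Riemann--Hilbert analysis, in which one local parametrix covers the whole transition. The theorems are proved in Section \ref{sec:int}. The key step there is to sum the kernel up to the line $x=y_m$, which is frozen away from the tacnode. Up to exponentially small errors, the covariance then becomes a non-oscillatory integral. Throughout, $c$ and $C$ are positive constants independent of $L$.

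\section{Proof of Proposition \ref{prop:PII}}\label{sec:PII}

Uniqueness and $\det\Psi=1$ follow from Liouville's theorem. For $k=0$ we have the Flaschka--Newell problem for the Hastings--McLeod solution. It is solvable for real $s$, with $u=v=q$ \cite{DZ,FIKN}. The map $\Psi(Z)\mapsto(-1)^k\sigma_1\Psi(-Z)\sigma_1$ exchanges $k$ with $-k$ and $u$ with $v$. So we may assume $k\ge0$.

Suppose the problem with index $k$ is solvable for all real $s$. The matrix $\widehat\Psi=\Psi e^{\theta_0\sigma_3/2}$ has constant jumps. Therefore
\[
\partial_s\widehat\Psi=\mat{-Z/2}uv{Z/2}\widehat\Psi,
\]
and $\partial_Z\widehat\Psi\,\widehat\Psi^{-1}$ is a polynomial. The first equation gives $b'=-uv$. It also shows that the coefficient of $Z^{-2}$ in $(\Psi Z^{-k\sigma_3})_{12}$ is $-u'-bu$. Finally, it determines the coefficients in $\Psi\sigma_3\Psi^{-1}=\sigma_3+\sum_jA_jZ^{-j}$ recursively, and
\[
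A_1=-2\mat0uv0,\qquad A_3=2\mat{u'v-uv'}{2u^2v-u''}{2uv^2-v''}{uv'-u'v}.
\]
The coefficient of $Z^{-1}$ in $\partial_Z\widehat\Psi\,\widehat\Psi^{-1}$ vanishes, which means $2k\sigma_3+A_3-sA_1=0$. Hence
\begin{equation}\label{eq:ode}
u''=(s+2\Q_k)u,\qquad u'v-uv'=-k .
\end{equation}

We now argue by induction. Assume that $u$ has no real zeros, that $u\to0$ as $s\to+\infty$, and that $\Q_k$ is positive and bounded as $s\to+\infty$. This holds for $k=0$. Riccati comparison in \eqref{eq:ode} gives $u'/u\sim-\sqrt s$. Multiplying out the expansions shows that
\[
\mat{Z+u'/u}{-u}{1/u}0\Psi
\]
solves the problem with index $k+1$, with coefficients $\tilde v=-1/u$ and $\tilde b=b+u'/u$. Thus $\Q_{k+1}=-\tilde b'=(u'/u)^2-s-\Q_k$, and
\[
\tilde u/\tilde v=\Q_{k+1}u^2=u'^2-(s+\Q_k)u^2\to0\qquad\text{as }s\to+\infty .
\]
By \eqref{eq:ode} with index $k+1$, the derivative of $\tilde u/\tilde v$ is $-(k+1)u^2$. Therefore $\Q_{k+1}=(k+1)u^{-2}\int_s^\infty u^2$. This is positive and asymptotic to $(k+1)/(2\sqrt s)$. Moreover $\tilde u=-\Q_{k+1}u$ has no zeros and tends to $0$. The induction is complete, with $q_k=(-1)^ku$. \qed

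\medskip
We also need the behavior of $\Psi$ uniformly in $s$. Put $\varrho=\sqrt{1+|s|}$, and let
\[
\theta_1(Z;s)=\begin{cases}Z^3/3-sZ,&s\ge0,\\ \frac13(Z^2-2s)^{3/2},&s\le0,\end{cases}
\]
with the branch that behaves like $Z^3/3$ at infinity.

\begin{lemma}\label{lem:model}
Let either $k=0$ and $s\in\mathbb R$, or $k$ be fixed and $s$ bounded. Then $\Psi=O(e^{C\varrho^3}(1+|Z|)^{|k|})$, and for $|Z|\ge C\varrho$,
\[
\Psi e^{(\theta_0-\theta_1)\sigma_3/2}Z^{-k\sigma_3}=\mat{1+O(\varrho/Z)}{\frac uZ(1+O(\varrho/Z))}{-\frac vZ(1+O(\varrho/Z))}{1+O(\varrho/Z)} .
\]
\end{lemma}

\begin{proof}
For bounded $s$ this is the expansion at infinity, since $uv\ne0$. For $k=0$ and $|s|\to\infty$ it is read off from the steepest descent analysis of Deift and Zhou \cite{DZ}, see also \cite[Chapter 11]{FIKN}, which we recall.

As $s\to+\infty$, move the contours through the saddles $\pm\sqrt s$. The jumps are then exponentially close to $I$. The entry $\Psi_{12}$ is the Cauchy transform of $-e^{\theta_0}\Psi_{11}$, a density concentrated near $\sqrt s$ with total variation $O(\Ai(s))$. Expanding the Cauchy kernel gives the claim for this entry, and the others are similar.

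As $s\to-\infty$, put $\lambda=Z/\sqrt{-2s}$. Then $\Psi e^{(\theta_0-\theta_1)\sigma_3/2}$ is a product of three factors. The first is a Cauchy integral of the form $I+O(\varrho^{-3})$. The second is the parametrix built from $\big(\frac{\lambda-i}{\lambda+i}\big)^{1/4}$, with Airy functions near $\pm i$. The third is an explicit triangular matrix, which is $O(e^{C\varrho^3})$ for bounded $\lambda$ and exponentially close to $I$ for large $\lambda$. Expand in $1/\lambda$ and use $q\asymp\varrho$.
\end{proof}

\section{Phase functions and contours}\label{sec:phase}

Let $E_l=t_l$ for small $l$ and $E_l=1/t_l$ for large $l$, so that $zE_l'/E_l=X_l$. Define
\[
F^-_\x(z)=z^{-x}\prod_{l\in I_m}E_l(z),\qquad F^+_\x(z)=z^{N+k-x}\prod_{l\notin I_m}E_l(z)^{-1}.
\]
Then $z\,\partial_z\log F^\pm_\x=x^\pm_m-x$ and $F^-_\x/F^+_\x=e^\theta$. The ratio $F^\pm_\x/F^\pm_{\x'}$ does not depend on the sign, and we write it as $F_\x/F_{\x'}$. For $m\le m'$ it equals $z^{x'-x}/t_{m,m'}$. Put $e_l=z^{-\mu_l}E_l$. Near $z=1$,
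\begin{equation}\label{eq:taylor}
\log e_l=\mp\frac{\nu_l}2(\log z)^2+\frac{\kappa_l}6(\log z)^3+O((\log z)^4),
\end{equation}
with the minus sign for small $l$. Also $\theta=\sum_l\log e_l-s\ell\log z$.

For small $\eta\ge0$, the curve $\Re(z-\log z)=1+\eta$ has a bounded part $\Gi_\eta$ and an unbounded part. For $\eta=0$ this is the Szeg\H o curve. We close the unbounded part by an arc of the circle $|z|=r_0+\eta$ through the negative axis, where $r_0$ is a large constant, and call the result $\Go_\eta$. All these contours are oriented counterclockwise. They cross the positive axis at points $z_\eta=1\mp\sqrt{2\eta}+O(\eta)$. They enclose all $\rho_l$ and no $1/\rho_l$. They are nested, they lie on the two sides of $\T$, and they move away from $\T$ as $\eta$ increases.

\begin{lemma}\label{lem:descent}
For every $l$,
\[
|e_l(z)|\le|e_l(z_\eta)|\,e^{-c|z-z_\eta|^3}\ \text{ on }\Go_\eta,\qquad |e_l(z)|\ge|e_l(z_\eta)|\,e^{c|z-z_\eta|^3}\ \text{ on }\Gi_\eta .
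\]
\end{lemma}

\begin{proof}
A direct computation gives $d\log e_l=\phi_l\;d(z-\log z)$, where $\phi_l=\mu_l/(\rho_l-z)$ for small $l$ and $\phi_l=\mu_l/(1-\rho_lz)$ for large $l$. In both cases $\Im\phi_l>0$ for $\Im z>0$. Follow either curve from $z_\eta$ into the upper half plane. Then $d(z-\log z)$ is a positive multiple of $i$ on the outer curve, and of $-i$ on the inner one. So $\log|e_l|$ decreases on the former and increases on the latter. Near $1$ its rate of change is at least $c\,|z-1|\Im z$, which gives the cubic bound. On the closing arc $|e_l|\le\frac12$ if $r_0$ is large. The lower half plane follows by conjugation.
\end{proof}

\begin{lemma}\label{lem:bounds}
Let $\y=(m,y)$ and $\y'=(m',y')$, with $y-y_m$ and $y'-y_{m'}$ both $o(L)$. Let $\eta>0$ be small and fixed.
\begin{enumerate}
\item[\rm(a)] $F^-_\y$ and $1/F^+_\y$ are at most $e^{o(L)}$ on $\Go_{1/L}$. The same holds for $F^+_\y$ and $1/F^-_\y$ on $\Gi_{1/L}$.
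\item[\rm(b)] If $m$ is on the left, then $1/F^-_\y$ is $O(e^{-cL})$ on $\Gi_\eta$, and so is $1/F^+_\y$ on $\Go_\eta$.
\item[\rm(c)] If $m$ is on the right, then $F^-_\y$ is $O(e^{-cL})$ on $\Go_\eta$, and so is $F^+_\y$ on $\Gi_\eta$.
\item[\rm(d)] If $m\le m'$, then $|F_\y/F_{\y'}|\le1$ on $\T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Up to factors $z^{o(L)}$, the functions $F^-_\y$ and $1/F^+_\y$ are products of the $e_l$. By Lemma \ref{lem:descent}, it suffices to check (a)--(c) at $z_\eta$. There \eqref{eq:assume} and \eqref{eq:taylor} give $\log F_\y^\pm=V_m\eta+O(L\eta^{3/2})+o(L)$. Part (d) holds because $|t_l|\ge1$ on $\T$.
\end{proof}

\begin{lemma}\label{lem:slice}
Let $x(z)$ be a sum of some of the $X_l(z)$, and let $\Omega=\{z:\Im x(z)/\Im z<0\}$, extended by continuity to the real line.
\begin{enumerate}
\item[\rm(a)] For real $x$, the equation $x(z)=x$ has at most one root $z(x)$ with $\Im z>0$. It has none unless $-L<x<x(1)$.
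\item[\rm(b)] $\Omega$ contains the poles of $x(z)$ inside $\T$ and none of the others. If $x'(1)\ne0$, then $1\in\Omega$ exactly when $x'(1)<0$.
\item[\rm(c)] If $\Phi$ is entire and $f$ is analytic near $\partial\Omega$, then
\[
\oint_{\partial\Omega}\Phi(x(z))f'(z)\,dz=\int\Phi'(x)\big(f(z(x))-f(\overline{z(x)})\big)\,dx .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\Im X_l/\Im z=-\rho_l/|z-\rho_l|^2$ for small $l$, and $\Im X_l/\Im z=\rho_l/|1-\rho_lz|^2$ for large $l$. This gives (b). If only one type of column occurs, it also shows that all roots are real, and the lemma is trivial. Otherwise there is a real root between any two consecutive poles of the same type, which leaves two roots. For $x\ge x(1)$ these lie between the two groups of poles. For $x\le-L$ they lie in $[0,\infty]$ outside all poles. This proves (a).

Thus $x(z)$ parametrizes the part of $\partial\Omega$ in the upper half plane injectively. It decreases along it, since $\Im x<0$ to its left. It increases along the mirror image. Integration by parts gives (c).
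\end{proof}

\section{Orthogonal polynomials and Riemann--Hilbert problem}\label{sec:RH}

\subsection{Splitting the kernel}

Let $\mathbf c_+$ and $\mathbf c_-$ be the second column of $Y$ inside and outside $\T$. Both continue analytically to $\mathbb C\setminus\{0\}$, and $\mathbf c_+-\mathbf c_-=W\mathbf p$. Let $T_+$ and $T_-$ be the products of the $t_l$ over large and over small columns. Put
\[
\mathbf r_1=-z^{N+k}\mathbf c_-/T_-,\qquad \mathbf r_2=\mathbf c_+/T_+ .
\]
Then $\mathbf r_1+e^{-\theta}\mathbf r_2=T_+\mathbf p$, and $\mathbf r_1\wedge\mathbf r_2=\det Y=1$. Define
\[
R=(R_1,R_2)=\begin{cases}
(\mathbf r_1+e^{-\theta}\mathbf r_2,\ \mathbf r_2)&\text{inside }\Gi_0,\\
(\mathbf r_1,\ \mathbf r_2)&\text{between }\Gi_0\text{ and }\Go_0,\\
(\mathbf r_1,\ \mathbf r_2+e^{\theta}\mathbf r_1)&\text{outside }\Go_0 .
\end{cases}
\]
This is the usual transformation for a full circle \cite{BDJ,CDKL}. The matrix $R$ is analytic off the two contours. It has the jumps of Problem \ref{rhp:Psi}, with $\theta$ in place of $\theta_0$. Moreover $Rz^{-k\sigma_3}$ has a limit at infinity.

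Put $\mathbf f_\x=F^-_\x\mathbf r_1+F^+_\x\mathbf r_2$ and $\mathbf g_\x=\mathbf r_2/F^-_\x+\mathbf r_1/F^+_\x$. Then
\begin{equation}\label{eq:fg}
\begin{aligned}
&\mathbf f_\x=F^-_\x R_1,\quad \mathbf g_\x=R_1/F^+_\x&&\text{inside }\Gi_0,\\
&\mathbf f_\x=F^+_\x R_2,\quad \mathbf g_\x=R_2/F^-_\x&&\text{outside }\Go_0 .
\end{aligned}
\end{equation}

\begin{proposition}\label{prop:split}
We have
\begin{equation}\label{eq:split}
\widehat K(\x,\x')=-\frac{\chi_{m<m'}}{2\pi i}\oint_\T\frac{F_\x}{F_{\x'}}\frac{dz}z+\frac1{(2\pi i)^2}\oint\oint\frac{\mathbf f_\x(z)\wedge\mathbf g_{\x'}(w)}{z-w}\,\frac{dz\,dw}z .
\end{equation}
Each of the four terms of the double integral may have its own contours, provided that a contour carrying $\mathbf r_1$ lies outside a contour carrying $\mathbf r_2$. If $m<m'$, then $\widehat K(\x,\x')$ also equals the double integral alone, with both variables on $\T$.
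\end{proposition}

\begin{proof}
One checks that $\mathbf f_\x=z^{-x}t_{0,m}\mathbf p$ and $\mathbf g_\x=z^xW\mathbf p/t_{0,m}$. So the double integral in Proposition \ref{prop:DK} is minus the one in \eqref{eq:split}, and the full integrand has no pole at $z=w$. This gives the last claim.

Now take $|z|>|w|$ and separate the four terms. Those with $\mathbf r_1\wedge\mathbf r_1$ and $\mathbf r_2\wedge\mathbf r_2$ have no pole. Only the term with $\mathbf r_2(z)\wedge\mathbf r_1(w)$ has its contours in the wrong order. Exchanging them produces $-\frac1{2\pi i}\oint(F_\x/F_{\x'})\frac{dz}z$. For $m>m'$ this cancels the single integral of $-K$, and for $m=m'$ it cancels $\delta_{\x,\x'}$.
\end{proof}

\subsection{Asymptotics of $R$}

Wedge products do not change if $R$ is multiplied on the left by a constant matrix of determinant one. We use this freedom in the next statement.

\begin{proposition}\label{prop:R}
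Let $\mathbb D$ be a sufficiently small fixed disk around $1$. Assume {\rm(A)} or {\rm(B)}.
\begin{enumerate}
\item[\rm(a)] $R$ is at most $e^{o(L)}$ on bounded sets.
\item[\rm(b)] On bounded sets outside $\mathbb D$ we have $R=S\,D^{\sigma_3}$, with a zero-free analytic scalar $D$ satisfying $D'/D=o(L)$, and
\[
S(z)=\mat{1+o(1)}{\frac u\ell\big(\frac1{z-1}+o(1)\big)}{-\frac v\ell\big(\frac1{z-1}+o(1)\big)}{1+o(1)} .
\]
Here $u,v=o(\ell)$ and $uv=\Q_k(\hat s)(1+o(1))\ge e^{-o(L)}$. If $k=0$ and $s$ is bounded from below, then $D'/D=o(1)$.
\item[\rm(c)] In regime {\rm(B)}, $R(e^{Z/\ell})-\Psi(Z)\to0$ locally uniformly off $\pm\Sigma$. Moreover $R(z)=O((1+\ell|z-1|)^{|k|})$ on bounded sets.
\end{enumerate}
\end{proposition}

\begin{proof}
We use a Painlev\'e II parametrix, as in \cite{BDJ,CK}. The local coordinate is a variant of that of \cite{CFU}, chosen to work for unbounded $s$.

\emph{The local coordinate.} Put $\epsilon=s/\ell^2=o(1)$. By \eqref{eq:assume} and \eqref{eq:taylor},
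\[
\theta/\ell^3=\tfrac13\zeta_0^3-\epsilon\log z,
\]
where $\zeta_0=(z-1)+O((z-1)^2)$ is conformal near $1$, uniformly in $L$. Work in the Banach algebra of absolutely convergent Laurent series in $z-1$, on a circle of twice the radius of $\mathbb D$. We look for $\zeta$ analytic inside this circle, $\epsilon_1\in\mathbb R$ and $c_1\in\mathbb R$ such that
\[
\theta_1(\zeta(z);\epsilon_1)+c_1-\theta(z)/\ell^3
\]
contains only negative powers. On the circle $\theta_1(\zeta;\epsilon_1)=\zeta^3/3-\epsilon_1\zeta+O(\epsilon_1^2)$, and it has a Lipschitz derivative in $(\zeta,\epsilon_1)$. For $\epsilon=0$ a solution is $(\zeta_0,0,0)$. The linearization at this solution is
\[
(\dot\zeta,\dot\epsilon_1,\dot c_1)\mapsto\zeta_0^2\dot\zeta-\zeta_0\dot\epsilon_1+\dot c_1 .
\]
On functions with real coefficients, this is a bijection onto the series without negative powers, with uniformly bounded inverse. The implicit function theorem gives a solution with
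\[
\zeta=\zeta_0+O(\epsilon),\qquad \epsilon_1=\epsilon+O(\epsilon^2),\qquad c_1=O(\epsilon^2).
\]
In particular $\zeta$ is conformal on $\mathbb D$ and vanishes at some $z_*=1+O(\epsilon)$.

Put $s_1=\ell^2\epsilon_1$. By homogeneity of $\theta_1$, the function $G=\frac12\big(\theta-\theta_1(\ell\zeta;s_1)\big)$ continues analytically from $\partial\mathbb D$ to the exterior, including infinity. It satisfies $G=O(L\epsilon^2)$. If $s\ge0$, then $G$ is constant, and comparing critical values shows $s_1=\hat s$. If $s\le0$, then $s_1=s(1+o(1))$. In both cases $\Q_k(s_1)/\Q_k(\hat s)\to1$.

\emph{The parametrix.} From now on $\Psi,\theta_0,u,v$ are taken with parameter $s_1$. We bend the rays $\pm\Sigma$ so that they contain the images under $\ell\zeta$ of the contours of $R$ in $\mathbb D$. This does not affect Lemma \ref{lem:model}. Let $D=(\ell(z-z_*))^ke^{-G}$ and
\[
P=\begin{cases}
\big(\frac{z-z_*}{\zeta}\big)^{k\sigma_3}\,\Psi(\ell\zeta)\,e^{(\theta_0(\ell\zeta)-\theta)\sigma_3/2}&\text{in }\mathbb D,\\
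D^{\sigma_3}&\text{outside }\mathbb D .
\end{cases}
\]
Then $S=RP^{-1}$ has no jumps in $\mathbb D$, and we normalize it by $S(\infty)=I$. On $\Gi_0\cup\Go_0$ outside $\mathbb D$, its jumps are $I+O(e^{-cL})$, by Lemma \ref{lem:descent} and because $G=o(L)$.

On $\partial\mathbb D$ we have $S_{\rm out}=S_{\rm in}J$. Here $J$ is the matrix of Lemma \ref{lem:model} at $Z=\ell\zeta$, conjugated by $(\frac{z-z_*}\zeta)^{k\sigma_3}$. Since $\varrho/\ell\to0$, we have $J=I+o(1)$, and $S$ is given by a Neumann series. Apart from the errors $O(e^{-cL})$, each contribution to $S_{12}$ contains a factor $J_{12}=O(u/\ell)$. So outside $\mathbb D$, the entry $S_{12}$ equals $\frac u\ell(1+o(1))$ times the principal part at $z_*$ of $(\frac{z-z_*}\zeta)^{2k}\zeta^{-1}$, up to an error $o(u/\ell)$. The same reasoning applies to $S_{21}$. The errors $O(e^{-cL})$ are negligible, since $|u|,|v|\ge e^{-o(L)}$. This proves (b).

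By the maximum principle, $\theta_0(\ell\zeta)-\theta=O(L\epsilon^2)$ in $\mathbb D$. As $\varrho^3=o(L)$, part (a) follows from Lemma \ref{lem:model}. In regime (B) we have $L\epsilon^2\to0$, $s_1-s\to0$ and $\ell\zeta(e^{Z/\ell})\to Z$, which gives (c).
\end{proof}

\section{Analysis of contour integrals}\label{sec:int}

\subsection{Symmetries}

The class of models satisfying \eqref{eq:assume} is invariant under the reflection $x\mapsto N-1-x$ and under the time reversal $m\mapsto L-m$. Each of these exchanges small and large columns and replaces $k$ by $-k$. The reflection exchanges lower and upper, and the reversal exchanges left and right. Up to a bounded shift in $x$, they act on the saddle points by $z\mapsto1/\bar z$, which preserves $\mathcal P$. They move the separating line by $o(L)$.

So it suffices to prove Theorem \ref{thm:main} when $m\le m'$ and $m$ is on the left, provided we allow cutoffs $y=y_m+o(L)$ and $y'=y_{m'}+o(L)$, with $y=y'$ if $m=m'$. We assume this, and write $\y=(m,y)$ and $\y'=(m',y')$.

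\subsection{Contour deformations}

Let $n(\x)$ be the indicator that $\x$ is occupied. For bounded complex $a,a'$, put $\omega=e^{a/L}$ and $\omega'=e^{a'/L}$, and
\[
B^-(a)=\sum_{x<y}\omega^{x-y}n(m,x),\qquad B^+(a')=\sum_{x'\ge y'}\omega'^{\,x'-y'}n(m',x').
\]
Fix a small $\eta>0$, and take $\mathbb D$ so small that it does not meet $\Gi_\eta\cup\Go_\eta$. Let $\Gamma'=\Go_\eta$ if $m'$ is on the left, and $\Gamma'=\Gi_{2\eta}$ if $m'$ is on the right. Covariances of complex variables are understood bilinearly.

\begin{proposition}\label{prop:cov}
Up to an error $O(e^{-cL})$, the covariance of $B^-(a)$ and $B^+(a')$ equals
\begin{multline}\label{eq:cov}
-\frac1{(2\pi i)^2}\oint_{\Gi_\eta}dw\oint_{\Gamma'}dw'\;\frac{F^-_\y(\omega w)}{F^-_\y(w)}\,\frac{F^+_{\y'}(\omega'w')}{F^+_{\y'}(w')}\\
\times\frac{R_1(\omega w)\wedge R_1(w')}{\omega w-w'}\;\frac{R_2(\omega'w')\wedge R_2(w)}{\omega'w'-w}.
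\end{multline}
\end{proposition}

\begin{proof}
The covariance is
\[
-\sum_{x<y}\sum_{x'\ge y'}\omega^{x-y}\omega'^{\,x'-y'}\widehat K(\x,\x')\widehat K(\x',\x).
\]
We insert \eqref{eq:split}, with variables $z,w'$ in the first kernel and $z',w$ in the second. The two geometric series give
\begin{equation}\label{eq:geom}
\frac z{\omega w-z}\quad(z\text{ inside }w),\qquad \frac{z'}{z'-\omega'w'}\quad(z'\text{ outside }w'),
\end{equation}
and $\x,\x'$ are replaced by $\y,\y'$. We first sum on circles near $\T$, and then deform the contours while keeping their order.

Call a variable \emph{split at level $\eta$} if its $\mathbf r_1$ term is integrated over $\Go_\eta$ and its $\mathbf r_2$ term over $\Gi_\eta$. On these contours $\mathbf r_1=R_1$ and $\mathbf r_2=R_2$, respectively. By Lemma \ref{lem:bounds} and Proposition \ref{prop:R}(a), we have three estimates.
\begin{itemize}
\item[(i)] A variable split at level $1/L$ contributes at most $e^{o(L)}$.
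\item[(ii)] A variable split at a fixed level contributes $O(e^{-cL})$, if it carries $\mathbf g$ for a site on the left, or $\mathbf f$ for a site on the right.
\item[(iii)] After a residue at a pole in \eqref{eq:geom} is taken on a contour of fixed level, the merged variable contributes at most $e^{o(L)}$. This follows from \eqref{eq:fg}, because $F^\pm(\omega w)/F^\pm(w)=O(1)$.
\end{itemize}
All denominators below are at least $cL^{-1/2}$ in modulus. Thus a term is $O(e^{-cL})$ as soon as it has a variable of type (ii), while the others are of type (i) or (iii).

\emph{Case 1: $m'$ on the left, product of the two double integrals.} We split $w$ and $w'$, and place the six contours as follows, from the inside out:
\[
w'\in\Gi_{3\eta},\quad z\in\Gi_{2\eta},\quad w\in\Gi_\eta,\quad w'\in\Go_\eta,\quad z'\in\Go_{2\eta},\quad w\in\Go_{3\eta}.
\]
This order is the one required by Proposition \ref{prop:split} and by \eqref{eq:geom}. Now move $z$ and $z'$ to $\T$. The only poles crossed are $z=\omega w$ with $w\in\Gi_\eta$, and $z'=\omega'w'$ with $w'\in\Go_\eta$. By \eqref{eq:fg}, the term with both residues is \eqref{eq:cov}. In each of the other three terms, $w$ or $w'$ is still of type (ii). We split the variables left on $\T$ at level $1/L$, which crosses no pole. So these terms are $O(e^{-cL})$.

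\emph{Case 1, the single integral.} If $m<m'$, there is also the term coming from the single integral in $\widehat K(\x,\x')$. Its variable $\sigma$ carries $F_\y/F_{\y'}$ and plays the roles of both $z$ and $w'$ in \eqref{eq:geom}. Put $\sigma$ on $\Gi_{2\eta}$, split $w$ at level $\eta$, and split $z'$ at level $1/L$. Then move $\sigma$ to $\T$. We obtain three terms.
\begin{itemize}
\item The integral with $\sigma\in\T$ is $O(e^{-cL})$, by Lemma \ref{lem:bounds}(d), (i) and (ii).
\item The residue at $\sigma=\omega w$, $w\in\Gi_\eta$, turns $1/F^-_\y(w)$ into $O(1)/F^-_{\y'}(w)$. This is still exponentially small, because $m'$ is on the left.
\item The residue at $\sigma=z'/\omega'$, $z'\in\Gi_{1/L}$, turns $F^+_{\y'}(z')$ into $O(1)F^+_\y(z')$. This is at most $e^{o(L)}$, and $w$ is still of type (ii).
\end{itemize}

\emph{Case 2: $m'$ on the right.} For $\widehat K(\x,\x')$ we use the last statement of Proposition \ref{prop:split}, so there is no pole between $z$ and $w'$. The kernel $\widehat K(\x',\x)$ has no single integral. Split $w$ at level $\eta$ and $z'$ at level $2\eta$, and put $z,w'$ on $\Gi_{3\eta}$. Now move $z$ and $w'$ to $\T$. We cross $z=\omega w$ with $w\in\Gi_\eta$, and $w'=z'/\omega'$ with $z'\in\Gi_{2\eta}$. By \eqref{eq:fg}, the term with both residues is again \eqref{eq:cov}.

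In each of the other terms, $w$ or $z'$ is of type (ii). If only one of $z,w'$ remains on $\T$, we split it at level $1/L$. If both remain, we split both. As in the proof of Proposition \ref{prop:split}, this adds a residue at $z=w'$. That residue is an integral of $F_\y/F_{\y'}$ over $\T$, and it is controlled by Lemma \ref{lem:bounds}(d). Hence all these terms are $O(e^{-cL})$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Insert Proposition \ref{prop:R}(b) into \eqref{eq:cov}. The scalar factors combine to
\[
\frac{D(\omega w)\,D(w')}{D(w)\,D(\omega'w')}=1+o(1).
\]
For the columns of $S$ we have
\begin{align*}
\frac{S_1(w)\wedge S_1(w')}{w-w'}&=-\frac v\ell\Big(\frac1{(w-1)(w'-1)}+o(1)\Big),\\
\frac{S_2(w')\wedge S_2(w)}{w'-w}&=-\frac u\ell\Big(\frac1{(w-1)(w'-1)}+o(1)\Big).
\end{align*}
Also $F^-_\y(\omega w)/F^-_\y(w)=e^{a(x^-_m(w)-y)/L}+o(1)$, and likewise for $F^+_{\y'}$. The double integral therefore factorizes. Since $\Q_k(\hat s)\ge e^{-o(L)}$, the error in Proposition \ref{prop:cov} is negligible, and
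\begin{equation}\label{eq:fact}
\Cov\big(B^-(a),B^+(a')\big)=-\frac{\Q_k(\hat s)}{\ell^2}\big(\Lambda^-(a)\Lambda^+(a')+o(1)\big),
\end{equation}
where
\[
\Lambda^-(a)=\oint_{\Gi_\eta}\frac{e^{a(x_m^-(w)-y)/L}}{(w-1)^2}\frac{dw}{2\pi i},\qquad \Lambda^+(a')=\oint_{\Gamma'}\frac{e^{a'(x_{m'}^+(w)-y')/L}}{(w-1)^2}\frac{dw}{2\pi i}.
\]

We apply Lemma \ref{lem:slice} to $x_m^-$ and to $N+k-x^+_{m'}$. Their derivatives at $1$ are $V_m$ and $-V_{m'}$. So in each case, the contour encloses $1$ exactly when $1\in\Omega$, and it can be deformed to $\partial\Omega$. Take $f(z)=1/(1-z)$, for which $f(z)-f(\bar z)=2\pi i\,\mathcal P(z)$. We get
\[
\Lambda^-(a)=a\,\mathcal P^-_m(\varphi_a),\qquad \Lambda^+(a')=-a'\,\mathcal P^+_{m'}(\psi_{a'}),
\]
where $\varphi_a(x/L)=\omega^{x-y}$ and $\psi_{a'}(x/L)=\omega'^{\,x-y'}$. In particular $\Lambda^\pm(0)=0$.

Summation by parts shows that
\[
H^-_m(\varphi_a)=\frac{\omega}{L(\omega-1)}\big(B^-(0)-B^-(a)\big)+\text{constant},
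\]
and the same identity holds for $H^+_{m'}$ and $B^+$. Thus \eqref{eq:fact} proves the theorem for $\varphi_a$ and $\psi_{a'}$, uniformly for $|a|=|a'|=1$. Cauchy's formula in $a$ and $a'$ extends it to polynomials.

Finally, by Remark \ref{rem:loops}, the covariance in the theorem is the integral of $\varphi\otimes\psi$ against a positive measure on a fixed compact set. The case $\varphi=\psi=1$ shows that this measure has mass $O(\Q_k(\hat s)/\ell^2)$. The functionals $\mathcal P^\pm_m$ are also positive, with bounded mass and support. The theorem now follows from the Weierstrass approximation theorem. \qed

\subsection{Proof of Theorem \ref{thm:GFF}}

Label the holes at abscissa $m$ as $\lambda_i(m)-i$ and $N-1+i-\tilde\lambda_i(m)$, for $i\ge1$. Holes jump up in small columns and down in large columns. They never reach the old position of a neighbor, and a jump of length $j$ has weight $\rho_l^j$. Hence $(\lambda,\tilde\lambda)$ is a pair $(\lambda^0,\tilde\lambda^0)$ of independent Schur processes, conditioned on the event that the two families also obey this rule with respect to each other. This event is decreasing. By the FKG inequality there is a coupling with $\lambda\subset\lambda^0$ and $\tilde\lambda\subset\tilde\lambda^0$. We show that the coupled fields are close.

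By symmetry, consider the lower family with $m$ on the left. By \cite{OR}, the points $\lambda^0_i-i$ have the kernel \eqref{eq:split}, with only the term $F^-_\x/F^-_{\x'}$ kept in the double integral and with $\mathbf r_1(z)\wedge\mathbf r_2(w)$ replaced by $1$. Let $\omega=e^{1/L}$. Sum the diagonal of this kernel against $\omega^{x-y_m}$ over $x\ge y_m$. By Lemma \ref{lem:bounds}(a) and (b), the result is $O(e^{-cL})$. The analogous bound holds for $\tilde\lambda^0$. By the coupling, the cutoff at $y_m$ separates the two families in both models, up to exponentially small errors.

Put $U(a)=\sum_ie^{a(\lambda_i(m)-i-y_m)/L}$, and define $U^0(a)$ in the same way. To compute $\mathbb EU(1)$, sum $\omega^{x-y_m}\widehat K(\x,\x)$ over $x<y_m$. Split $w$, and start with $z$ on a circle between $|w|$ and $\omega|w|$ for the inner contour of $w$. Then move $z$ outwards, as in Proposition \ref{prop:cov}. This gives
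\[
\mathbb EU(1)=\frac1{2\pi i}\oint_{\Gi_\eta}\frac{F^-_\y(\omega w)}{F^-_\y(w)}\,\frac{R_1(\omega w)\wedge R_2(w)}{(\omega-1)w}\,dw+O(e^{-cL}).
\]
The mean of $U^0(1)$ is the same integral with the wedge product replaced by $1$. By Proposition \ref{prop:R}(b) and Cauchy's estimates, the wedge product is $1+o(1/L)$. Hence $\mathbb E[U^0(1)-U(1)]\to0$.

The difference $U^0(1)-U(1)$ is a sum of non-negative terms, and all holes that move stay above $-L-1$. So it bounds, up to a constant, the change of $\frac1L\sum_x\varphi(x/L)h(m,x)$ under the coupling, for any polynomial $\varphi$. Thus each $H^\pm_m(\varphi)$ is within $o(1)$ in $L^1$ of the same statistic for the two independent Schur processes.

For these the central limit theorem follows by a standard argument \cite{Ahn,BCGS}. Let $\omega_j=e^{a_j/L}$ with $\Re a_j>0$, and let the contours be nested, with earlier columns inside. The joint moments of the $U^0(a_j)$, at columns $m_j$, are
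\[
\oint\!\cdots\!\oint\prod_{i<j}\Big(1+\frac{(\omega_i-1)(\omega_j-1)w_iw_j}{(\omega_iw_i-w_j)(w_i-\omega_jw_j)}\Big)\prod_j\frac{F^-_{\y_j}(\omega_jw_j)}{F^-_{\y_j}(w_j)}\frac{dw_j}{2\pi i(\omega_j-1)w_j}.
\]
Expand the first product. A cumulant of order $n$ is a sum over connected graphs on $n$ vertices, so it is $O(L^{2-n})$. For $n\ge2$ it is analytic in the $a_j$, which gives the same bound for polynomial statistics. The covariance of the sums of $\Phi_1$ and of $\Phi_2$ over the holes is therefore
\[
\frac1{(2\pi i)^2}\oint\oint\frac{\Phi_1(x^-_{m_1}(w_1))\,\Phi_2(x^-_{m_2}(w_2))}{(w_1-w_2)^2}\,dw_1\,dw_2+o(1).
\]
The domains $\Omega$ for $x_m^-$ increase with $m$. We may thus apply Lemma \ref{lem:slice}(c) in $w_1$ with $f(w_1)=1/(w_2-w_1)$. We then apply it in $w_2$ with $f(w_2)=\log\frac{w_2-z}{w_2-\bar z}$, where $z=z^-(m_1,x)$. The result is $\iint\Phi_1'(x)\Phi_2'(x')\,\mathcal G(z^-(m_1,x),z^-(m_2,x'))\,dx\,dx'$. Summation by parts, with $\Phi_1'(x)=\frac1L\varphi(x/L)$ and $\Phi_2'(x)=\frac1L\psi(x/L)$, completes the proof. \qed

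\subsection{Proof of Theorem \ref{thm:local}}

For $m<m'$, the function $1/t_{m,m'}$ is the generating function of a sum of independent signed geometric variables. Its mean is $y_m-y_{m'}+O(1)$ and its variance is $V_m-V_{m'}$. By the local central limit theorem, the single integral in \eqref{eq:split} gives the first term of \eqref{eq:limit}.

In the double integral, split $z$ at level $\ell^{-2}$ and $w$ at level $2\ell^{-2}$. Put $z=e^{Z/\ell}$ and $w=e^{Z'/\ell}$. By \eqref{eq:taylor}, $F^\pm_\x(z)\to\mathcal F^\pm_{\tau,\xi}(Z)$. Since $0<\beta<1$, both $I_m$ and its complement contain at least $cL$ columns. So by Lemma \ref{lem:descent}, each of the factors $F^\pm_\x$ and $1/F^\pm_{\x'}$ is bounded on its contour by $Ce^{-c|Z|^3+C|Z|}$, in the respective variable. Proposition \ref{prop:R}(c) and dominated convergence give \eqref{eq:limit}.

It remains to identify the kernel for $k=0$. Let $A$ be the operator on $L^2(0,\infty)$ with kernel $\Ai(s+a+a')$. Its square is the Airy kernel on $(s,\infty)$, so $\|A\|<1$. Put $\mathcal M=\left(\begin{smallmatrix}1&A\\A&1\end{smallmatrix}\right)$. Fix $j$, and fix $Z'$ on the contour of $\Psi_j$. The row vector with entries $\Psi_i(Z)\wedge\Psi_j(Z')/(Z-Z')$, $i=1,2$, has the jumps of $\Psi$. It vanishes at infinity and has a single simple pole, at $Z'$. Write it as this pole term plus a Cauchy integral of its jumps, and express each Cauchy kernel as a Laplace integral. For $Z$ on the respective contours, the two entries become
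\[
\int_0^\infty e^{-Za}\gamma_1(a)\,da,\qquad \int_0^\infty e^{Za}\gamma_2(a)\,da .
\]
Here $\mathcal M\gamma=(e^{Z'a},0)^T$ if $j=2$, and $\mathcal M\gamma=(0,e^{-Z'a})^T$ if $j=1$. Therefore the double integral in \eqref{eq:limit} equals $\langle\Theta,\mathcal M^{-1}\Theta^*\rangle$, where $\Theta=(\Theta_-,\Theta_+)$, $\Theta^*=(\Theta^*_-,\Theta^*_+)$, and
\[
\Theta_\mp(a)=\int_{\pm\Sigma}\mathcal F^\mp_{\tau,\xi}(Z)\,e^{\mp Za}\frac{dZ}{2\pi i},\qquad \Theta^*_\mp(a)=\int_{\mp\Sigma}\frac{e^{\pm Za}}{\mathcal F^\mp_{\tau',\xi'}(Z)}\frac{dZ}{2\pi i}.
\]
These are extended Airy functions. Expanding $\mathcal M^{-1}$ in powers of $A$ gives the four-term series for the tacnode kernel in \cite[proof of Proposition 1.2]{FV}. The parameters there are $\lambda=\beta^2/(1-\beta)^2$ and $\tilde\sigma=s$. The time there is $\beta^{-2/3}\tau$, and the position plus $\sigma$ is $\beta^{-1/3}\xi$. \qed

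\end{document}
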